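# Universality of the KPZ exponents for one-dimensional particle systems with product invariant measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider attractive nearest-neighbour particle systems on $\mathbb Z$ with product invariant measures, a family that contains the zero range, misanthrope and bricklayers processes. At every density where the flux has nonzero curvature, we prove that the second class particle fluctuates on the scale $t^{2/3}$ and the current across the characteristic on the scale $t^{1/3}$. The bounds are two-sided and hold for all moments. No integrability or microscopic concavity is assumed. We deduce that the diffusivity has exact order $t^{1/3}$ for every nondegenerate finite-range lattice gas with Bernoulli invariant measures and nonzero flux curvature, attractive or not.

## 1. Introduction

Balázs, Farkas, Kovács and Rákos [2] study second class particles in a large family of conservative systems. For three special choices of rates, they show that a second class particle in a suitable shock performs a random walk. The central conjecture about this family concerns the same particle in equilibrium: whatever the rates, nonzero curvature of the flux should produce the Kardar–Parisi–Zhang (KPZ) exponents [4, 8]. We prove this conjecture and its counterpart for non-attractive lattice gases.

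### 1.1 Attractive systems

Let $I\subset\mathbb Z$ be a finite or infinite interval with at least two points, and let $\omega\in I^{\mathbb Z}$. A particle moves from $i$ to $i+1$ at rate $p(\omega_i,\omega_{i+1})$, and from $i+1$ to $i$ at rate $q(\omega_i,\omega_{i+1})$. Moves that would leave $I^{\mathbb Z}$ have rate zero. We make three assumptions.

**(A1) Attractivity.** The rate $p$ is nondecreasing in its first argument and nonincreasing in its second. The opposite holds for $q$.

**(A2) Product invariant measure.** There is a log-concave probability $\mu$ with support $I$ such that the reversed rates
$$\hat p(y,z)=p(y+1,z-1)\frac{\mu(y+1)\mu(z-1)}{\mu(y)\mu(z)},\qquad \hat q(y,z)=q(y-1,z+1)\frac{\mu(y-1)\mu(z+1)}{\mu(y)\mu(z)}$$
satisfy $(\hat p+\hat q-p-q)(y,z)=g(z)-g(y)$ for some function $g$. Terms with an argument outside $I$ are zero.

The tilts $\mu_\theta(z)\propto e^{\theta z}\mu(z)$ exist for $\theta$ near $0$ and also satisfy (A2).

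**(A3) Moments.** For $\theta$ near $0$, the functions $p,q,\hat p,\hat q$ have all moments under $\mu_\theta\otimes\mu_\theta$.

Every model in [2, Section 2] satisfies (A1) and (A2) at every density. Indeed, condition (2.4) there gives $\hat p(y,z)=p(z,y)$ and $\hat q(y,z)=q(z,y)$, and the cyclic condition (2.3) then gives $g$. For these models (A3) is the standing moment assumption of [4]. It allows exponentially growing zero range and bricklayers rates.

Let $\rho(\theta)$ be the mean of $\mu_\theta$, let $\rho=\rho(0)$, and let $\chi$ be the variance of $\mu$. The flux $H$ and the characteristic speed $V$ are defined by
$$H(\rho(\theta))=\int(p-q)\,d\mu_\theta^{\otimes2},\qquad V=H'(\rho).$$

Under $\mathbf P$ the process starts from $\mu^{\otimes\mathbb Z}$. The height $h_0(t)$ is the net current across the bond $(0,1)$ up to time $t$, and $h_{x-1}(t)-h_x(t)=\omega_x(t)$.

Under $\hat{\mathbf P}$ the initial marginal at the origin is replaced, as in [4, 6], by
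$$\hat\mu(y)=\chi^{-1}\sum_{z>y}(z-\rho)\mu(z).$$
The second class particle $Q(t)$ is the position of the discrepancy between the processes started from $\omega$ and $\omega+\delta_0$ in the basic coupling.

**Theorem 1.** *Assume (A1)–(A3). For every $m>0$ there is $C<\infty$ such that, for $t\ge1$,*
$$\hat{\mathbf E}|Q(t)-Vt|^m\le Ct^{2m/3},\qquad \mathbf E\big|h_{\lfloor Vt\rfloor}(t)-\mathbf Eh_{\lfloor Vt\rfloor}(t)\big|^m\le Ct^{m/3}.$$
*If $H''(\rho)\ne0$, there is also $c>0$ such that these quantities are at least $ct^{2m/3}$ and $ct^{m/3}$, respectively, for all large $t$.*

The flux need not be globally convex or concave. It is real analytic, so unless it is affine, the curvature condition holds outside a discrete set of densities. Independent random walks show that the condition cannot be dropped.

### 1.2 Lattice gases without attractivity

Consider an exclusion process on $\{0,1\}^{\mathbb Z}$ with translation-invariant, configuration-dependent jump rates. We make the assumptions of Quastel and Valkó [16].

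- **(G1)** Jumps have bounded length, and their rates depend on a bounded neighbourhood.
- **(G2)** The Bernoulli product measures are invariant.
- **(G3)** The integers $d$ for which the rates of $x\to x+d$ and $x+d\to x$ have positive sum in every environment generate $\mathbb Z$.

Let $H(\rho)$ be the mean current across a bond at density $\rho\in(0,1)$. Put $V=H'(\rho)$ and $\chi=\rho(1-\rho)$. In equilibrium, the two-point function and the diffusivity are
$$S(x,t)=\operatorname{Cov}(\eta_0(0),\eta_x(t)),\qquad D(t)=\frac1{\chi t}\sum_x(x-Vt)^2S(x,t).$$

**Theorem 2.** *Under (G1)–(G3), $D(t)\le Ct^{1/3}$ for $t\ge1$. If $H''(\rho)\neq0$, then also $D(t)\ge ct^{1/3}$ for some $c>0$ and all large $t$.*

### 1.3 Previous results

Developing a coupling method of Cator and Groeneboom [9], Balázs and Seppäläinen [7] obtained the exponents for the asymmetric simple exclusion process (ASEP). Balázs, Komjáthy and Seppäläinen [4] proved the bounds on $Q$ for $1\le m<3$, and on the height variance, conditionally on a coupling property called *microscopic concavity* and a tail bound. Besides ASEP, these hypotheses were verified for:

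- totally asymmetric zero range processes with constant rate [3], or with concave rates whose increments decay geometrically [4];
- the totally asymmetric exponential bricklayers process [5], using the random walk theorem of [2].

Landon, Noack and Sosoe [13] obtained the variance exponent for non-integrable diffusions whose potential has a third derivative of fixed sign. Limit laws are known for integrable models such as ASEP [1, 11].

For finite-range exclusion with configuration-independent rates, Quastel and Valkó [15] proved $D(t)\le Ct^{1/3}$ and a matching lower bound for the Laplace transform. Quastel and Sarkar [14] study convergence of such processes to the KPZ fixed point. These works compare with totally asymmetric simple exclusion, and the flux is exactly quadratic. For the class (G1)–(G3) with $H''(\rho)\ne0$, the best bounds I know are those of [16]:
$$c\lambda^{-1/4}\le\lambda^2\int_0^\infty e^{-\lambda t}\,tD(t)\,dt\le C\lambda^{-1/2}.$$
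The conjectured order there is $\lambda^{-1/3}$.

Theorem 1 removes both extra hypotheses of [4] and covers all moments. Theorem 2 proves the conjecture just stated, and does so pointwise in time. We do not identify limit distributions.

### 1.4 The main idea

We differentiate a space-time covariance at its initial end. This produces a sum of $R$ local currents with no constant or linear part. Integration by parts turns the covariance into $\mathbf E\sum_{i\le R} b_iu_i$. Here the $b_i$ are centred and nearly independent, and $u_i$ is a function of the second class particle started at $i$.

We know nothing about how $u$ depends on $b$. However, these second class particles cannot cross, so $i\mapsto u_i$ has controlled total variation. Summation by parts then bounds the sum, path by path, by the maximum of a random walk, which has order $\sqrt R$. This gives $|Q(t)-Vt|\lesssim R+tR^{-1/2}$, and we take $R=t^{2/3}$.

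For Theorem 2, we construct an attractive system with exactly the flux of the given lattice gas and compare the two resolvents.

## 2. Preliminaries

In Sections 2–4 we assume (A1)–(A3). Write $\xi_i(t)=\omega_i(t)-\rho$. Variables without a time argument are taken at time $0$, and $\|\cdot\|_k$ is the $L^k(\mathbf P)$ norm. Constants may depend on the model, the density and the order of a moment. A sequence is *negligible* if it is $O(n^{-k})$ for every $k$.

### 2.1 Construction

Give each bond two independent unit-intensity Poisson processes of points $(s,u)\in(0,\infty)^2$. A point of the first causes a right jump at time $s$ if its mark $u$ is at most the current value of $p$ on that bond. The second does the same for left jumps and $q$. Using the same points for different initial states gives the basic coupling.

Let $\omega^n$ be the process on the ring $\Lambda_n=\{-n+1,\dots,n\}$. By (A2), the product measure solves the balance equations. The mean total jump rate is finite, so the chain is nonexplosive and stationary. Its time reversal has generator
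$$L^*F=\sum_i\hat p_i\,[F(\omega+\delta_i-\delta_{i+1})-F(\omega)]+\hat q_i\,[F(\omega-\delta_i+\delta_{i+1})-F(\omega)],$$
where $\hat p_i=\hat p(\omega_i,\omega_{i+1})$, and similarly for the other rates.

**Lemma 3.** *Fix $T$. Outside an event of negligible probability, $\omega^n$ and $\omega^{n+1}$ make the same jumps on all bonds touching $[-n/2,n/2]$ up to time $T$. The number of jumps on a given bond has all moments bounded uniformly in $n$. Both statements are uniform for $\theta$ near $0$.*

*Proof.* Put $r_i=p_i+q_i$. A path that visits $\{r_i>a\}$ either is in this set at time $T$ or leaves it earlier. By stationarity and (A3),
$$\mathbf P\Big(\sup_{s\le T}r_i(s)>a\Big)\le\mathbf P(r_i>a)+T\,\mathbf E\big[1_{\{r_i>a\}}(r_{i-1}+r_i+r_{i+1})\big]\le C_{k,T}\,a^{-k}.$$
The number of jumps is at most the number of Poisson points with mark below this supremum. This proves the moment claim.

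Outside a negligible event, all rates in both processes therefore stay below $\sqrt n$. A disagreement starts at the boundary. To reach the central bonds, it needs a time-ordered chain of $l=\lfloor n/4\rfloor$ points on consecutive bonds, all with marks at most $\sqrt n$. The probability that such a chain exists anywhere on the ring is at most $Cn(2T\sqrt n)^l/l!$, which is negligible.

Finally, for $|\theta|\le\varepsilon$ we have $\mu_\theta^{\otimes2}\le C(\mu_{-\varepsilon}^{\otimes2}+\mu_\varepsilon^{\otimes2})$. This gives uniformity. ∎

By Borel–Cantelli, $\omega^n$ is eventually independent of $n$ on each bounded space-time window. The limit is the stationary process on $\mathbb Z$. The same proof compares translated rings, so the construction commutes with translations.

Lemma 3 shows that $\|h_x(t)-h^n_x(t)\|_k$ is negligible. It also shows that the covariances between local variables used below decay faster than any power of the distance, uniformly on bounded time intervals.

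Apply Dynkin's formula to the reversed ring process and let $n\to\infty$. For polynomials $F_0,F_1$ in finitely many coordinates, we obtain
$$\frac d{dt}\mathbf E[F_0(\omega(0))F_1(\omega(t))]=\mathbf E[(L^*F_0)(\omega(0))F_1(\omega(t))].\tag{1}$$

### 2.2 Second class particles do not cross

Call a site $i$ *admissible* if $\omega_i+1\in I$. For such $i$, let $Q_i(t)$ be the position of the discrepancy between the processes started from $\omega$ and $\omega+\delta_i$. Thus $Q=Q_0$. Each $Q_i$ comes from a separate one-particle perturbation of the same background, with the same Poisson points.

On a ring, (A1) ensures that there is always exactly one discrepancy and that it makes nearest-neighbour steps. This passes to $\mathbb Z$. Indeed, $\mu$ has full support, so almost sure statements about $\omega$ also hold for $\omega+\delta_i$. The chain bound in Lemma 3 then keeps the discrepancy in $[-n/2,n/2]$ for all large $n$.

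**Lemma 4.** *If $i<j$ are admissible, then $Q_i(t)\le Q_j(t)$ for all $t$.*

*Proof.* If the particles meet, the two perturbed configurations coincide from then on. So it suffices to exclude a swap across a bond at a single Poisson point.

Let the background values on the bond be $(y,z)$. A right-jump point with mark $u$ moves a discrepancy to the right only if $p(y,z)<u\le p(y+1,z)$. It moves one to the left only if $p(y,z+1)<u\le p(y,z)$. These conditions are incompatible. For a left-jump point the two conditions are $q(y+1,z)<u\le q(y,z)$ and $q(y,z)<u\le q(y,z+1)$, which are also incompatible. ∎

For a function $F$ of the initial state and the Poisson points, put $D_iF=F(\omega+\delta_i)-F(\omega)$ at admissible sites, and $D_iF=0$ elsewhere. At admissible sites,
$$D_i\omega_x(t)=1_{\{Q_i(t)=x\}},\qquad D_ih_x(t)=1_{\{Q_i(t)>x\}}-1_{\{i>0\}}.\tag{2}$$

### 2.3 Integration by parts

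For $a:I\to\mathbb R$ with $\mu$-mean zero, define
$$\mathcal Ta(y)=\frac1{\mu(y)}\sum_{z>y}a(z)\mu(z).$$
This vanishes at $\max I$, if that exists. Let $\tau=\chi\hat\mu/\mu$ be the image of $z\mapsto z-\rho$ under $\mathcal T$. It is positive except at $\max I$. Write $Df(y)=f(y+1)-f(y)$. Part (c) below is a classical inequality of Chernoff type; see [12].

**Lemma 5.** *Let $k\geq2$, let $a\in L^k(\mu)$ be centred, and let $f\in L^2(\mu)$. Then*

- (a) $\|\mathcal Ta\|_{L^k(\mu)}\le C\|a\|_{L^k(\mu)}$;
- (b) $\int af\,d\mu=\int\mathcal Ta\cdot Df\,d\mu$;
- (c) $\operatorname{Var}_\mu f\le\int\tau\,(Df)^2\,d\mu$.

*Proof.* (a) If $I$ is unbounded above, log-concavity gives $\kappa<1$ and $y_1$ such that $\mu(y+n)\le\kappa^n\mu(y)$ for $y\ge y_1$. By Minkowski's inequality,
$$\|1_{\{y\ge y_1\}}\mathcal Ta\|_{L^k(\mu)}\le\sum_{n\ge1}\kappa^{n(1-1/k)}\|a\|_{L^k(\mu)}.$$
For the lower tail, use $\mathcal Ta(y)=-\mu(y)^{-1}\sum_{z\le y}a(z)\mu(z)$ in the same way. Only finitely many $y$ remain.

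(b) Sum by parts, using $\mu(y-1)\mathcal Ta(y-1)=\mu(y)(\mathcal Ta+a)(y)$. The sums converge absolutely by (a).

(c) Let $z,z'$ be independent with law $\mu$. By Cauchy–Schwarz,
$$\operatorname{Var}_\mu f=E[(f(z)-f(z'))^2;z'<z]\le\sum_yDf(y)^2\,E[z-z';\,z'\le y<z].$$
The last expectation equals $\tau(y)\mu(y)$. ∎

Since $d\hat{\mathbf P}=\chi^{-1}\tau(\omega_0)\,d\mathbf P$, we recover the identities of [6]:
$$\mathbf E[\xi_0\,\xi_x(t)]=\chi\hat{\mathbf P}(Q(t)=x),\qquad \operatorname{Var}h_x(t)=\chi\hat{\mathbf E}|Q(t)-x|.\tag{3}$$
The first follows from (2) and Lemma 5(b). In particular, $Q(t)$ has all moments.

For the second, let $h'=h_{x+n}(t)-h_n(0)$, which is a translate of $h_x(t)$. Then
$$h_x(t)-h'=\sum_{x<i\le x+n}\xi_i(t)-\sum_{0<i\le n}\xi_i.\tag{4}$$
By the first identity, the right side has variance $2\chi\hat{\mathbf E}\min(n,|Q(t)-x|)$. As $n\to\infty$, $h'$ becomes independent of $h_x(t)$ by Lemma 3. This proves the second identity.

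## 3. The upper bounds in Theorem 1

### 3.1 The key estimate

Put $\hat\jmath_i=\hat p_i-\hat q_i$, so that $L^*\omega_i=\hat\jmath_i-\hat\jmath_{i-1}$. Define $w_i=w(\omega_i,\omega_{i+1})$ by
$$\hat\jmath_i=H(\rho)+V\xi_i+w_i.$$
The mean of $\hat\jmath_i$ under $\mu_\theta^{\otimes2}$ is $H(\rho(\theta))$. Evaluating and differentiating at $\theta=0$ gives
$$\mathbf Ew_i=0,\qquad\mathbf E[w_i(\xi_i+\xi_{i+1})]=0.\tag{5}$$

Let $\bar w(z)=\sum_yw(y,z)\mu(y)$, and set
$$\alpha_i=\mathcal T\big[w(\cdot,\omega_{i+1})-\bar w(\omega_{i+1})\big](\omega_i),\qquad\beta_i=\mathcal T\bar w(\omega_{i+1}).$$
These variables have all moments by Lemma 5(a). Also, $\alpha_i=0$ unless $i$ is admissible, and $\beta_i=0$ unless $i+1$ is admissible. Applying Lemma 5(b) in the coordinates $i$ and $i+1$ gives, for $F\in L^2(\mathbf P)$,
$$\mathbf E[w_iF]=\mathbf E[\alpha_iD_iF+\beta_iD_{i+1}F].\tag{6}$$
Taking $F=\xi_i+\xi_{i+1}$ and using (5), we find $\mathbf E(\alpha_i+\beta_i)=0$.

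**Lemma 6.** *Let $(c_i)$ be deterministic and supported in a finite interval $[a,b]$. For a sequence $u$, let $[u]$ be the maximum of $|u_i|$ plus the total variation of $u$, both taken along the admissible sites in $[a,b+1]$. There is a random variable $M$ such that, simultaneously for all $u$,*
$$\Big|\sum_ic_i(\alpha_iu_i+\beta_iu_{i+1})\Big|\le M\,[u],\qquad\text{and}\qquad\|M\|_k\le C_k\Big(\sum_ic_i^2\Big)^{1/2}\ \text{ for all }k\ge1.$$

*Proof.* Let $M$ be the largest absolute partial sum of the sequence
$$c_a\alpha_a,\ c_a\beta_a,\ c_{a+1}\alpha_{a+1},\ c_{a+1}\beta_{a+1},\ \dots$$
Terms attached to inadmissible sites vanish. Delete them and sum by parts to get the first inequality.

For the second, note that
$$M\le\max_n\Big|\sum_{i\le n}c_i(\alpha_i+\beta_i)\Big|+\Big(\sum_ic_i^2\alpha_i^2\Big)^{1/2}.$$
The variables $\alpha_i+\beta_i$ with even $i$ are independent and centred, as are those with odd $i$. Apply the Doob and Marcinkiewicz–Zygmund inequalities to each family. For the last term, apply Minkowski's inequality in $L^{k/2}$, taking $k\ge2$ without loss of generality. ∎

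### 3.2 The second class particle

It suffices to treat even $m\ge2$. Fix an integer $R\ge1$. Put $\varphi_t(x)=(x-Vt)^m$ and $\psi_t(x)=\varphi_t(x)-\varphi_t(x-1)$. By convexity, $\psi_t$ is nondecreasing. Using (3), define
$$Y(t)=R^m+\frac1R\sum_{i=1}^R\hat{\mathbf E}\varphi_t(Q(t)+i)=R^m+\frac1{\chi R}\sum_{i=1}^R\sum_x\varphi_t(x)\,\mathbf E[\xi_i\xi_x(t)].$$
By Minkowski's inequality,
$$\ell(t):=\big(\hat{\mathbf E}|Q(t)-Vt|^m\big)^{1/m}\le2Y(t)^{1/m}.$$

We first bound
$$X=\max\{|Q_i(t)-Vt|:\ 1\le i\le R+1,\ i\text{ admissible}\},$$
with $\max\emptyset=0$. Fix $y_0$ with $y_0,y_0+1\in I$. Let $i_+$ be the first site $j>R$ with $\omega_j=y_0$, and let $i_-$ be the last such site $j\le0$. Since $\tau(y_0)>0$,
$$\mathbf E\big[1_{\{\omega_j=y_0\}}|Q_j(t)-j-Vt|^m\big]\le C\ell(t)^m.$$
Put $k=m-\frac12$. Hölder's inequality and the geometric laws of $i_+-R$ and $-i_-$ give
$$\mathbf E|Q_{i_\pm}(t)-i_\pm-Vt|^k\le C\ell(t)^k\sum_j\mathbf P(i_\pm=j)^{1-k/m}\le C\ell(t)^k.$$
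By Lemma 4, every particle in the definition of $X$ lies between $Q_{i_-}(t)$ and $Q_{i_+}(t)$. Hence
$$\|X+1\|_{m-1/2}\le C(R+\ell(t))\le CY(t)^{1/m}.\tag{7}$$

By (1) and translation invariance,
$$\frac d{dt}\mathbf E[\xi_i\xi_x(t)]=\mathbf E\big[(V\xi_i+w_i)(\xi_x(t)-\xi_{x+1}(t))\big].$$
Sum by parts in $x$ and use (2), (3) and (6):
$$\begin{aligned}Y'(t)={}&\frac1R\sum_{i=1}^R\hat{\mathbf E}\big[(\partial_t\varphi_t+V\psi_t)(Q(t)+i)\big]\\&+\frac1{\chi R}\,\mathbf E\sum_{i=1}^R\big[\alpha_i\psi_t(Q_i(t))+\beta_i\psi_t(Q_{i+1}(t))\big].\end{aligned}$$
The decay of covariances justifies termwise differentiation, and (7) justifies moving the sum over $x$ inside the last expectation.

We have $|\partial_t\varphi_t+V\psi_t|(x)\le C(1+|x-Vt|)^{m-2}$. So the first line is at most $CY^{1-2/m}\le CR^{-1}Y^{1-1/m}$.

In the second line, $u_i=\psi_t(Q_i(t))$ is monotone along admissible sites by Lemma 4. Thus $[u]\le C(X+1)^{m-1}$. By Lemma 6, Hölder's inequality and (7), the second line is at most
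$$CR^{-1}\|M\|_{2m-1}\,\|X+1\|_{m-1/2}^{m-1}\le CR^{-1/2}Y^{1-1/m}.$$

Therefore $(Y^{1/m})'\le CR^{-1/2}$, with $C$ independent of $R$ and $t$. Since $Y(0)\le2R^m$,
$$\ell(t)\le C\big(R+tR^{-1/2}\big).$$
Taking $R=\lceil t^{2/3}\rceil$ proves the first upper bound.

### 3.3 The height

Fix $t\ge1$ and an even $m\ge2$, and put $R=t^{2/3}$. For an integer $n\ge1$, choose a smooth $b:\mathbb R\to[0,1]$ that equals $1$ on $[0,n]$, vanishes outside $[-R,n+R]$, and satisfies $|b'|\le C/R$ and $|b''|\le C/R^2$. Define
$$Z_s=\sum_ib(i+Vs)\,\xi_i-\sum_{0<i\le n}\xi_i(s),\qquad Y(s)=R^{m/2}+\mathbf EZ_s^m.$$
The constants below do not depend on $n$ or $t$. Since $Z_0$ is a sum of $O(R)$ independent centred terms, $Y(0)\le CR^{m/2}$.

Put $c_i=b(i+Vs)-b(i+1+Vs)$. Then $\sum c_i=0$ and $\sum c_i^2\le C/R$. A jump of $L^*$ across the bond $(i,i+1)$ changes the first sum in $Z_s$ by $\pm c_i$. So (1) and Taylor's formula give
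$$\begin{aligned}Y'(s)\le{}&mV\,\mathbf E\Big[Z_s^{m-1}\sum_i\big(b'(i+Vs)+c_i\big)\xi_i\Big]+m\sum_ic_i\,\mathbf E[w_iZ_s^{m-1}]\\&+C\,\mathbf E\Big[(1+|Z_s|)^{m-2}\sum_ic_i^2(\hat p_i+\hat q_i)\Big].\end{aligned}$$
The first term involves $O(R)$ nonzero coefficients, each of size $O(R^{-2})$. It is therefore at most $CR^{-3/2}Y^{1-1/m}$. The third term is at most $CR^{-1}Y^{1-2/m}$.

For the second term, use (6) with
$$u_i=D_i(Z_s^{m-1})=(Z_s+d_i)^{m-1}-Z_s^{m-1},\qquad d_i=b(i+Vs)-1_{\{0<Q_i(s)\le n\}}.$$
Lemma 4 gives $[d]\le C$, so $[u]\le C(1+|Z_s|)^{m-2}$. By Lemma 6, this term is at most $CR^{-1/2}Y^{1-2/m}$.

Since $Y^{2/m}\ge R\ge1$, we conclude that $Y'\le CR^{-3/2}Y=CY/t$. Hence $\|Z_t\|_m\le C\sqrt R$.

Let $x=\lfloor Vt\rfloor$. Replacing $b(i+Vt)$ by $1_{\{-x<i\le n-x\}}$ changes $Z_t$ by $O(\sqrt R)$ in $L^m$. By (4) and translation invariance, the resulting variable has the law of $h'-h_x(t)$. Let $n\to\infty$, so that $h'$ becomes an independent copy of $h_x(t)$. Jensen's inequality gives
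$$\|h_x(t)-\mathbf Eh_x(t)\|_m\le C\sqrt R=Ct^{1/3}.$$

## 4. The lower bounds in Theorem 1

We test the height against the square of the initial mass fluctuation in a window. Quadratic test functions of this kind are also used in hydrodynamic projection bounds [10].

Fix $t\geq1$, put $x=\lfloor Vt\rfloor$, and write $h=h_x(t)$. Under the initial law $\mu_\theta^{\otimes\mathbb Z}$ we have $\mathbf E_\theta h=tH(\rho(\theta))-x\rho(\theta)$. Since $|Vt-x|\le1$,
$$\partial_\theta^2\mathbf E_\theta h\big|_{\theta=0}=t\chi^2H''(\rho)+O(1).$$

Let $\mathcal F_n=\sigma(\omega_i:i\in\Lambda_n)$ and
$$P_n=\Big(\sum_{i\in\Lambda_n}\xi_i\Big)^2-2n\chi.$$
Then $(P_n)$ is an $(\mathcal F_n)$-martingale and $\|P_n\|_2\le Cn$.

For the ring approximation $h^n$, differentiating the product density gives $\partial_\theta^2\mathbf E_\theta h^n|_{\theta=0}=\mathbf E[P_nh^n]$. In the same way, $\mathbf E_\theta(h^{n+1}-h^n)$ and its first two derivatives are bounded by $Cn\|h^{n+1}-h^n\|_{L^2(\mathbf P_\theta)}$. By Lemma 3 this is negligible, uniformly near $\theta=0$. Thus $\mathbf E_\theta h^n$ converges in $C^2$, and
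$$\lim_{n\to\infty}\mathbf E[P_nh]=t\chi^2H''(\rho)+O(1).\tag{8}$$

We next show that a window of size $O(t^{2/3})$ captures most of this limit. Put $\bar h=\mathbf E[h\mid\omega(0)]$. The Efron–Stein inequality, Lemma 5(c), Jensen's inequality and (2) give
$$\begin{aligned}\|\bar h-\mathbf E[h\mid\mathcal F_n]\|_2^2&\le\sum_{i\notin\Lambda_n}\mathbf E\big[\tau(\omega_i)(D_ih)^2\big]\\&=\chi\sum_{i>n}\hat{\mathbf P}(Q(t)+i\le x)+\chi\sum_{i\le-n}\hat{\mathbf P}(Q(t)+i>x)\\&=\chi\,\hat{\mathbf E}\big(|Q(t)-x|-n\big)_+\ \le\ Ct^{10/3}n^{-4}.\end{aligned}$$
The last step uses the upper bound with $m=5$.

The increment $P_{2n}-P_n$ depends only on $\omega(0)$ and has conditional mean zero given $\mathcal F_n$. Therefore
$$|\mathbf E[(P_{2n}-P_n)h]|\le Cn\,\|\bar h-\mathbf E[h\mid\mathcal F_n]\|_2\le Ct^{5/3}/n.$$
Sum this over $n,2n,4n,\dots$, and use (8) together with $|\mathbf E[P_nh]|\le Cn\sqrt{\operatorname{Var}h}$. For every $n\ge1$,
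$$t\chi^2|H''(\rho)|\le C+Cn\sqrt{\operatorname{Var}h}+Ct^{5/3}/n.$$

Suppose $H''(\rho)\ne0$. Take $n=\lceil At^{2/3}\rceil$, with $A$ so large that the last term is at most half the left side. Then $\operatorname{Var}h\ge ct^{2/3}$ for large $t$. By (3), also $\hat{\mathbf E}|Q(t)-Vt|\ge ct^{2/3}$.

The upper bounds and the Paley–Zygmund inequality now show that each of the events
$$\{|h-\mathbf Eh|\ge c't^{1/3}\},\qquad\{|Q(t)-Vt|\ge c't^{2/3}\}$$
has probability bounded below, for some $c'>0$. This gives the lower bounds for every $m>0$ and completes the proof of Theorem 1. ∎

## 5. Proof of Theorem 2

The strategy of comparing resolvents is due to Sethuraman [17] and to Quastel and Valkó [15]. Estimate (11) below is a sector condition in the sense of Varadhan [18]. The new ingredient is a reference process with the same flux at every density, to which Theorem 1 applies.

Expectations, inner products and adjoints now refer to the Bernoulli($\rho$) measure.

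### 5.1 An attractive system with the same flux

Divide $\mathbb Z$ into blocks of $K$ sites. Choose $K$ so large that every jump, together with the sites that determine its rate, lies in two adjacent blocks. Let $\sigma_k$ be the configuration in block $k$, and let $y_k$ be its particle number.

Write the generator as $L=\sum_kL_k$. Here the $L_k$ are translates of one another, and $L_k$ involves only blocks $k$ and $k+1$ and contains all jumps between them.

Write $L_k^*1=\gamma(\sigma_k,\sigma_{k+1})$. Let $G$ be the average of $\gamma$ over its first argument, and $\tilde G$ its average over the second. Testing invariance on functions of one block gives $G+\tilde G=0$. Testing it on functions of two adjacent blocks gives $G(\sigma_1)+\gamma(\sigma_1,\sigma_2)+\tilde G(\sigma_2)=0$. Hence
$$L_k^*1=G(\sigma_{k+1})-G(\sigma_k).\tag{9}$$
Put $g(y)=\mathbf E[G(\sigma_0)\mid y_0=y]$.

Let $\bar p(y,z)$ be the conditional mean, given $(y_0,y_1)=(y,z)$, of the total jump rate from block $0$ to block $1$. Define $\bar q$ likewise for jumps from block $1$ to block $0$. These functions do not depend on $\rho$. With $\kappa=1+\max(\bar p+\bar q)$, set
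$$p(y,z)=\bar p(y,z)+\kappa y(K-z),\qquad q(y,z)=\bar q(y,z)+\kappa z(K-y).$$
We check (A1)–(A3) for $I=\{0,\dots,K\}$ and $\mu=\mathrm{Binomial}(K,\rho)$.

- **(A1).** If $z<K$, increasing $y$ by one raises $\kappa y(K-z)$ by at least $\kappa$, which exceeds any change in $\bar p$. If $z=K$, then $p=0$. The other three monotonicity conditions follow in the same way.
- **(A2).** Testing (9) on functions of $(y_k,y_{k+1})$ shows that $\bar p,\bar q$ satisfy (A2) with the function $g$. The added rates are reversible for $\mu\otimes\mu$, so they contribute zero.
- **(A3).** The rates are bounded.

The added net current is $\kappa K(y-z)$, which has mean zero. So for every $r\in(0,1)$, this *block model* has flux $H(r)$ at density $Kr$. At density $K\rho$ its speed is $V/K$ and its curvature is $H''(\rho)/K^2$.

We lift the block model to a generator $\tilde L=\sum_k\tilde L_k$ on $\{0,1\}^{\mathbb Z}$. Under $\tilde L_k$, a uniformly chosen particle of block $k$ moves to a uniformly chosen hole of block $k+1$ at rate $p(y_k,y_{k+1})$. The opposite move occurs at rate $q(y_k,y_{k+1})$. In addition, the occupations of each pair of neighbouring sites inside block $k$ are exchanged at rate one. The block sums then evolve as the block model.

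The exchanges inside a block are symmetric, and the rest of $\tilde L_k$ commutes with permutations inside blocks. Therefore $\tilde L_k^*1$ depends only on $(y_k,y_{k+1})$, and (A2) identifies it:
$$\tilde L_k^*1=g(y_{k+1})-g(y_k).\tag{10}$$

### 5.2 Comparison of resolvents

Work on a ring of $n$ blocks, with $n$ large. By (9) and (10), both generators preserve the Bernoulli measure.

Let $\mathcal E_k(f)$ be the sum of $\mathbf E[(f(\eta^{x,x+1})-f(\eta))^2]$ over the bonds inside the union of blocks $k$ and $k+1$, where $\eta^{x,x+1}$ denotes the exchanged configuration. Put $\mathcal E=\sum_k\mathcal E_k$. Then
$$\langle f,-Lf\rangle\ge c\,\mathcal E(f),\qquad\langle f,-\tilde Lf\rangle\ge c\,\mathcal E(f).$$
For $\tilde L$, this holds because every nearest-neighbour exchange has rate at least one. For $L$, use (G3) to write such an exchange as a bounded product of allowed exchanges and apply Cauchy–Schwarz, as in [16].

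Let $\Pi_k$ be conditional expectation given $y_k+y_{k+1}$ and the configuration outside these two blocks. Exchanges connect all two-block configurations with the same particle number, and $K$ is fixed. Hence
$$\|f-\Pi_kf\|_2^2\le C\mathcal E_k(f).$$

Define
$$B_kf=\mathbf E\big[(G(\sigma_k)-g(y_k))f\ \big|\ y_k,\ (\sigma_l)_{l\ne k}\big],\qquad A_k=L_k-\tilde L_k+B_k-B_{k+1}.$$
Then $\sum_kA_k=L-\tilde L$. We have $B_k1=0$ and $B_k^*1=G(\sigma_k)-g(y_k)$. By (9) and (10), it follows that $A_k1=A_k^*1=0$.

The operator $A_k$ has norm bounded independently of $n$. It commutes with multiplication by functions of $y_k+y_{k+1}$ and the outside configuration. Consequently $A_k\Pi_k=\Pi_kA_k=0$, and summing over $k$ gives
$$|\langle f_1,(L-\tilde L)f_2\rangle|\le C\sqrt{\mathcal E(f_1)\mathcal E(f_2)}.\tag{11}$$

Let $j_k$ and $\tilde\jmath_k$ be the net jump rates from block $k$ to block $k+1$ under $L$ and $\tilde L$. Put
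$$W=\sum_k\Big(j_k-H(\rho)-\frac VK(y_k-K\rho)\Big),$$
and define $\tilde W$ in the same way using $\tilde\jmath_k$. By construction,
$$\Pi_k(j_k-\tilde\jmath_k)=-\kappa K\,\Pi_k(y_k-y_{k+1})=0.$$
Therefore
$$|\langle W-\tilde W,f\rangle|\le C\sqrt{n\,\mathcal E(f)}.\tag{12}$$

For $\lambda>0$, consider the nonnegative quadratic forms
$$a(U)=\langle U,(\lambda-L)^{-1}U\rangle,\qquad\tilde a(U)=\langle U,(\lambda-\tilde L)^{-1}U\rangle.$$
Put $f=(\lambda-L)^{-1}U$ and $\tilde f=(\lambda-\tilde L^*)^{-1}U$. Then $a(U)\ge c\mathcal E(f)$ and $\tilde a(U)\ge c\mathcal E(\tilde f)$. The resolvent identity and (11) give
$$|a(U)-\tilde a(U)|=|\langle\tilde f,(L-\tilde L)f\rangle|\le C\sqrt{a(U)\tilde a(U)}.$$
So $a$ and $\tilde a$ are comparable.

For $U=W-\tilde W$, (12) gives $a(U)\le C\sqrt{n\,a(U)}$, and hence $a(U)\le Cn$. The triangle inequality for $\sqrt a$ now yields
$$C^{-1}\le\frac{1+a(W)/n}{1+\tilde a(\tilde W)/n}\le C,\tag{13}$$
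uniformly in $n$ and $\lambda$.

### 5.3 The Green–Kubo relation

The rates are bounded and local, so the chain argument of Lemma 3 lets us pass from rings to $\mathbb Z$. In particular, $n^{-1}\mathbf E[W(\eta(0))W(\eta(s))]$ converges boundedly to a continuous positive definite function. Let $\nu$ be its spectral measure, which is finite. Then
$$u(t):=\lim_n\frac1n\mathbf E\Big(\int_0^tW(\eta(s))\,ds\Big)^2=\int\frac{2(1-\cos t\zeta)}{\zeta^2}\,\nu(d\zeta),$$
$$\Phi(\lambda):=\lim_n\frac{a(W)}n=\int\frac\lambda{\lambda^2+\zeta^2}\,\nu(d\zeta)=\frac{\lambda^2}2\int_0^\infty e^{-\lambda t}u(t)\,dt.$$
Define $\tilde u$ and $\tilde\Phi$ likewise from $\tilde L$ and $\tilde W$. We claim that, for $t\geq1$,
$$\sqrt{\chi tD(t)}=\sqrt{Ku(t)}+O(\sqrt t).\tag{14}$$

To see this, let $J_x$ be the net current across $(x,x+1)$ up to time $t$, and put $\xi_x=\eta_x(0)-\rho$. The conservation law $\eta_x(t)-\eta_x(0)=J_{x-1}-J_x$ and summation by parts give
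$$\sum_xS(x,t)=\chi,\qquad\sum_xxS(x,t)=\sum_x\operatorname{Cov}(\xi_0,J_x),\qquad\sum_xx^2S(x,t)=\sum_x\operatorname{Cov}(J_0,J_x).$$
Hence
$$\chi tD(t)=\lim_n\frac1{nK}\operatorname{Var}\sum_x(J_x-Vt\,\xi_x),$$
where the sum is over the ring.

By conservation, $\sum_xJ_x$ equals $K$ times the sum of the currents across block boundaries, plus an error. This error is the difference of a linear statistic with bounded coefficients at times $0$ and $t$, so its $L^2$ norm is $O(\sqrt n)$. The sum of the boundary currents is $\int_0^t\sum_kj_k\,ds$ plus a martingale of variance $O(nt)$. Since total mass is conserved, the centred sum $\sum_x(J_x-Vt\xi_x)$ equals $K\int_0^tW\,ds$ up to $O(\sqrt{nt})$ in $L^2$. This proves (14).

The same computation for the block model, together with (3), gives
$$\sqrt{\tilde u(t)}=\big(K\chi\,\hat{\mathbf E}(Q(t)-Vt/K)^2\big)^{1/2}+O(\sqrt t),$$
where $Q$ is the second class particle of the block model. By Theorem 1, $\tilde u(t)\le Ct^{4/3}$, with a matching lower bound for large $t$ if $H''(\rho)\ne0$. Taking Laplace transforms and using (13), we obtain
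$$\Phi(\lambda)\le C\lambda^{-1/3}\quad(\lambda\le1),\qquad\Phi(\lambda)\ge c\lambda^{-1/3}\quad(\lambda\text{ small},\ H''(\rho)\ne0).\tag{15}$$

### 5.4 Pointwise bounds

Since $2(1-\cos s)/s^2\le5/(1+s^2)$, we have
$$u(t)\le5t\,\Phi(1/t)\le Ct^{4/3}.$$

For the lower bound, let $0<\varepsilon<1$ and split the integral for $\Phi(\varepsilon/t)$ at $|\zeta|=1/t$:
$$\Phi(\varepsilon/t)\le\frac t\varepsilon\,\nu([-1/t,1/t])+2\varepsilon\,\Phi(1/t).$$
If $H''(\rho)\ne0$ and $t$ is large, (15) shows that the left side is at least $c\varepsilon^{-1/3}t^{1/3}$. The last term is at most $2C\varepsilon t^{1/3}$. Fixing $\varepsilon$ small gives $\nu([-1/t,1/t])\ge c't^{-2/3}$. Therefore
$$u(t)\ge\tfrac12t^2\,\nu([-1/t,1/t])\ge\tfrac12c't^{4/3}.$$
Both assertions of Theorem 2 now follow from (14). ∎
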